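\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\var}{var}

\title{Shortest Tours of Balls in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the traveling salesman problem with neighborhoods, we seek a shortest closed curve that meets each of $n$ given regions. Dumitrescu and T\'oth found a constant-factor approximation for the case that the regions are disks in the plane, with arbitrary radii and overlaps. For balls in higher dimensions, the approximability of the problem has remained open.

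We give a polynomial-time $O(\log\log n)$-approximation for arbitrary balls in every fixed dimension. We also prove that in every sufficiently large fixed dimension, a ratio of $\Omega(\log\log n/(\log\log\log n)^2)$ is unavoidable, unless 3SAT can be solved in time $2^{O(N^\gamma)}$ for every $\gamma>0$. Under this assumption, the best ratio in these dimensions is thus $(\log\log n)^{1+o(1)}$.
\end{abstract}

\section{Introduction}

Throughout, the dimension $d$ is fixed, and the constants in the asymptotic notation may depend on it. Balls are closed and Euclidean, and we allow the radius $\rad(B)$ of a ball $B$ to be zero. The balls given to an algorithm have rational centers and radii. Logarithms are binary.

A \emph{tour} of a finite family $\BB$ of balls in $\RR^d$ is a closed polygonal curve, possibly a single point, that meets every ball of $\BB$. We write $\len(T)$ for the length of a curve $T$ and let
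\[
\opt(\BB)=\min\{\len(T)\colon T\text{ is a tour of }\BB\}.
\]
If all radii are zero, then computing $\opt(\BB)$ is the Euclidean traveling salesman problem, which has a polynomial-time approximation scheme by the results of Arora~\cite{arora} and Mitchell~\cite{mitchell99}.

The generalization from points to regions was introduced by Arkin and Hassin~\cite{ah}. It is well understood when the regions are fat and either their overlaps or their sizes are restricted. Constant-factor approximations are known for disjoint fat convex regions~\cite{deberg}, for overlapping fat convex regions of comparable size~\cite{efs}, and for congruent balls in $\RR^d$~\cite{dtballs}. Chan and Jiang~\cite{cj} gave an approximation scheme for fat weakly disjoint regions. For arbitrary connected regions in the plane, Mata and Mitchell~\cite{mm} obtained the ratio $O(\log n)$.

The closest result to ours is due to Dumitrescu and T\'oth~\cite{dtdisks}, who found a constant-factor approximation for disks with no restriction on radii or overlaps. They reduce the problem to finding a minimum-weight hitting set for disks, and then apply an algorithm of Chan, Grant, K\"onemann and Sharpe~\cite{cgks}. The second step relies on the linear union complexity of disks, which has no analogue for balls in dimension three or more. With the greedy algorithm in its place, the approach gives the ratio $O(\log n)$. This leaves open whether a constant ratio is possible for balls in every fixed dimension, and if not, what the right ratio is. We are aware of no earlier sublogarithmic upper bound for any $d\ge3$.

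\section{Our results}

The reduction of~\cite{dtdisks}, which builds on the stratified grids of Mitchell~\cite{mitchell10}, rests on the following principle. Once a reference curve $\Gamma$ is fixed, a visit to a point at distance $h$ from $\Gamma$ can be charged about $h$. Both of our theorems use this principle, so we first prove it in a form that works in any dimension. The argument is that of the Vitali covering lemma.

\begin{lemma}\label{lem-vitali}
Let $\Gamma\subset\RR^d$ be compact, let $\BB$ be a finite family of balls disjoint from $\Gamma$, and let $T$ be a tour of $\BB$ that meets $\Gamma$. For a point $z$, let $\rho(z)=\dist(z,\Gamma)$ and let $U_z$ be the ball with center $z$ and radius $\rho(z)/2$. There is a finite set $Z\subseteq T\cap\bigcup\BB$ such that
\begin{itemize}
\item[(a)] the balls $U_z$ for $z\in Z$ are pairwise disjoint, and the part of $T$ in $U_z$ has length at least $\rho(z)/2$, and
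\item[(b)] for each $B\in\BB$, some $z\in Z$ satisfies $\dist(z,B)\le\rho(z)$ and
\[
\dist(B,\Gamma)\le\rho(z)\le3\bigl(\dist(B,\Gamma)+2\rad(B)\bigr).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Choose a point $z_B\in T\cap B$ for each $B\in\BB$. Process these points by non-increasing value of $\rho$, and add a point $z$ to $Z$ if $U_z$ is disjoint from the balls of all points added before. The tour passes through the center of $U_z$ and has to leave $U_z$ to meet $\Gamma$, which gives (a).

For each $B$, there is $z\in Z$ with $\rho(z)\ge\rho(z_B)$ and
\[
|z-z_B|\le\tfrac12\bigl(\rho(z)+\rho(z_B)\bigr)\le\rho(z).
\]
As $\rho(z)\le\rho(z_B)+|z-z_B|$, we also get $\rho(z)\le3\rho(z_B)$, and (b) follows.
\end{proof}

Conversely, a detour of length $O(h)$ is enough to visit all nearby balls that are not much smaller than $h$. For $x\in\RR^d$ and $h>0$, let $\Pi(x,h)$ consist of the points of the grid $x+\frac{h}{64d}\mathbb{Z}^d$ at distance at most $2h$ from $x$. This set has $O(1)$ points.

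\begin{observation}\label{obs-grid}
If $\dist(x,B)\le h\le64\rad(B)$, then the ball $B$ contains a point of $\Pi(x,h)$.
\end{observation}

Indeed, shrinking $B$ towards its point nearest to $x$ gives a ball of radius $h/64$ that lies in $B$ and within distance $2h$ of $x$. Any ball of this radius contains a grid point.

A ball can be much closer to $\Gamma$ than its radius, and so detours of many different sizes may compete to visit it. This is the source of the factor $\log n$. We show that it suffices to consider detours whose size is within a polylogarithmic factor of the radius, and obtain the following bound.

\begin{theorem}\label{thm-upper}
For every fixed $d$, there is a deterministic polynomial-time algorithm that, given a family $\BB$ of $n\ge4$ balls in $\RR^d$, returns a tour of $\BB$ of length $O(\log\log n)\cdot\opt(\BB)$.
\end{theorem}

In large dimensions, this ratio is optimal up to a factor of lower order.

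\begin{theorem}\label{thm-lower}
For every $\gamma>0$, there are $d_0$ and $c>0$ with the following property. Suppose that for some $d\ge d_0$, a polynomial-time algorithm approximates the shortest tour of $n$ balls in $\RR^d$ within the ratio
\[
\frac{c\log\log n}{(\log\log\log n)^2}
\]
for all sufficiently large $n$. Then the satisfiability of 3CNF formulas of length $N$ can be decided in time $2^{O(N^\gamma)}$.
\end{theorem}

Let us comment on these statements.
\begin{itemize}
\item[(i)] Assume that for some $\gamma>0$, 3SAT has no algorithm with running time $2^{O(N^\gamma)}$. Then in every sufficiently large fixed dimension, the best ratio achievable in polynomial time is $(\log\log n)^{1+o(1)}$. In particular, the theorem of Dumitrescu and T\'oth does not extend to all dimensions.
\item[(ii)] This assumption follows from the Satisfiability Hypothesis of Stearns and Hunt~\cite{sh}. It is consistent with the recent refutations of the Exponential Time Hypothesis; see~\cite{mit}.
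\item[(iii)] The dimension $d_0$ depends on the parameters of a PCP, and we do not compute it. For small dimensions, including $d=3$, we prove only the upper bound.
\end{itemize}

\section{Upper bounds}

The main tool is a lemma on the extreme points of a curve. It resembles the existence of $\varepsilon$-kernels~\cite{ahv}, except that each selected point has its own error and we bound the \emph{sum} of these errors.

\begin{lemma}\label{lem-kernel}
For every integer $k\ge0$, there is an integer $a_k\ge0$ as follows. Let $0<\varepsilon\le1/2$, let $\Gamma$ be a polygonal curve in $\RR^k$ of length at most $s$, and let $\sigma(u)=\max_{y\in\Gamma}\langle y,u\rangle$. There are at most $\varepsilon^{-a_k}$ pairs $(x,h)$, with $x\in\Gamma$ and \emph{weight} $h\ge0$, such that the total weight is at most $\varepsilon s$ and for every vector $u$ with $|u|\le1$, one of the pairs satisfies
\[
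\sigma(u)-\langle x,u\rangle\le h.
\]
\end{lemma}
\begin{proof}
We say that such a pair \emph{covers} $u$. We use induction on $k$. For $k=0$, one pair of weight zero suffices. For $k\ge1$, let
\[
K=(\varepsilon/3)^{-a_{k-1}},\qquad \eta=\frac{\varepsilon}{12kK},\qquad q=\Bigl\lceil\frac{3^{k+2}}{\varepsilon\eta^{k+1}}\Bigr\rceil,\qquad w=\frac sq.
\]
Split $\Gamma$ into subcurves $\Gamma_1,\ldots,\Gamma_q$ of length at most $w$, choose $x_j\in\Gamma_j$, and let
\[
N_j=\{u\colon |u|\le1\text{ and }\sigma(u)-\langle x_j,u\rangle\le w\}.
\]
The set $N_j$ is convex, since $\sigma$ is convex. It contains $0$, as well as every $u$ with $|u|\le1$ for which the maximum defining $\sigma(u)$ is attained on $\Gamma_j$. It suffices to cover these vectors for each $j$. Call $j$ \emph{wide} if $N_j$ contains a ball of radius $2\eta$, and \emph{narrow} otherwise.

We first cover $N_j$ for all wide indices. Let $Z$ be a maximal $\eta$-separated subset of the unit ball, so that $|Z|\le(3/\eta)^k$. For each wide $j$, there is $z_j\in Z$ such that $N_j$ contains the ball of radius $\eta$ around $z_j$. Suppose that $z_i=z_j=z$ and $x_i\ne x_j$, and let $e$ be the unit vector in the direction of $x_i-x_j$. From $z+\eta e\in N_j$ and $z\in N_i$ we get
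\[
\langle x_i-x_j,z+\eta e\rangle\le w\qquad\text{and}\qquad\langle x_j-x_i,z\rangle\le w.
\]
Adding these inequalities gives $|x_i-x_j|\le2w/\eta$. Hence the single pair $(x_i,3w/\eta)$ covers $N_j$ for all wide $j$ with $z_j=z_i$. We take one such pair for each point of $Z$ that occurs. Their total weight is at most $(3/\eta)^k\cdot3w/\eta\le\varepsilon s/3$.

Now let $j$ be narrow. By John's theorem, a convex body in $\RR^k$ lies in its largest inscribed ellipsoid dilated by the factor $k$. Therefore $N_j$ lies in a slab of width $4k\eta$; this also holds if its interior is empty. Since $0\in N_j$, there is a unit vector $e$ with $|\langle u,e\rangle|\le4k\eta$ for all $u\in N_j$. Let $\pi$ be the orthogonal projection onto $e^\perp$. The induction hypothesis for $\pi(\Gamma_j)$ and $\varepsilon/3$ gives at most $K$ pairs $(\pi x,h)$ with $x\in\Gamma_j$, of total weight at most $\varepsilon w/3$. We take the corresponding pairs $(x,h+4k\eta w)$.

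Suppose that $|u|\le1$ and $\sigma(u)$ is attained at $y\in\Gamma_j$. For the pair $(\pi x,h)$ that covers $\pi u$, we have
\[
\langle y-x,u\rangle=\langle\pi y-\pi x,\pi u\rangle+\langle y-x,e\rangle\langle u,e\rangle\le h+4k\eta w,
\]
and so $u$ is covered. The pairs taken for $j$ have total weight at most $\varepsilon w/3+4k\eta Kw=2\varepsilon w/3$.

Altogether, the weight is at most $\varepsilon s$. The number of pairs is at most $qK$, which is polynomial in $1/\varepsilon$.
\end{proof}

Next, we describe the preprocessing, which is similar to that of~\cite{dtdisks}. Fix a family $\BB$ of $n\ge4$ balls and write $\opt=\opt(\BB)$. Let $o$ be a point minimizing $\max_{B\in\BB}\dist(o,B)$, and let $\Delta$ be the minimum. Clearly $\Delta\le\opt$. This is a semialgebraic optimization problem in $d+1$ variables, so it can be solved in polynomial time~\cite{bpr}. If $\Delta=0$, we return $o$. Otherwise, after rescaling and rounding, we can assume that $o$ is rational, that every ball is at distance at most $1$ from $o$, and that $\opt\ge1/4$. By Observation~\ref{obs-grid}, the set $\Pi(o,1)$ meets all balls of radius at least $1$.

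Process the balls of radius less than $1$ by non-decreasing radius. \emph{Select} a ball $B$ if its center is at distance more than $4\rad(B)$ from the centers of all balls selected before. The selected balls remain pairwise disjoint when their radii are doubled. If there are at least two of them, an optimal tour crosses the shell between each selected ball and its double, and so their radii sum to at most $\opt$. If there is only one, its radius is less than $4\opt$. Moreover, each selected center is at distance at most $2$ from $o$. Thus $o$ and the selected centers lie on a closed curve of length $O(\opt)$. By doubling a minimum spanning tree of these points, we compute such a curve $\Gamma$. Let $L=\max(1,\len(\Gamma))$, so that $L=O(\opt)$. The selection rule ensures that
\begin{equation}\label{eq-skeleton}
\dist(B,\Gamma)\le3\rad(B)\qquad\text{whenever }\rad(B)<1.
\end{equation}
In particular, the balls of radius less than $1/n$ can be visited by detours from $\Gamma$ of total length at most $6$. It remains to visit the balls of
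\[
\CC=\{B\in\BB\colon 1/n\le\rad(B)<1\text{ and }B\cap\Gamma=\emptyset\}.
\]

Let $\varepsilon=1/\lceil\log n\rceil$ and $\delta=\varepsilon^{2(a_d+1)}$. A \emph{site} of \emph{weight} $h>0$ is a pair $(x,h)$ with $\dist(x,\Gamma)\le h$. It \emph{serves} a ball $B$ if
\[
\dist(x,B)\le h\qquad\text{and}\qquad\delta\rad(B)\le h\le64\rad(B).
\]
The site is \emph{dyadic} if $h$ is an integer power of two and $x\in\frac hd\mathbb{Z}^d$.

\begin{lemma}\label{lem-sites}
There is a set of dyadic sites of total weight $O(\opt)$ such that each ball of $\CC$ is served by one of them.
\end{lemma}
\begin{proof}
We first find sites that need not be dyadic, such that each $B\in\CC$ is served by a site of weight at most $15\rad(B)$.

Consider the balls $B\in\CC$ with $\dist(B,\Gamma)\ge\delta\rad(B)$. If there are any, an optimal tour comes within distance $3$ of $o$, and a detour turns it into a tour of length $O(\opt)$ that meets $\Gamma$. Apply Lemma~\ref{lem-vitali} to this tour and these balls, and take the sites $(z,\rho(z))$ for $z\in Z$. Their total weight is $O(\opt)$ by (a). They serve the balls as required by (b) and \eqref{eq-skeleton}.

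Now fix $r=2^{-i}$ with $1\le i\le\lceil\log n\rceil$, and consider the balls $B\in\CC$ with $r\le\rad(B)<2r$ and $\dist(B,\Gamma)<\delta\rad(B)$. Let $s=\sqrt\delta\,r$. Split $\Gamma$ into at most $2L/s$ subcurves of length at most $s$, and apply Lemma~\ref{lem-kernel} to each of them. For every resulting pair $(x,h)$, take the site $(x,h+3\delta r)$. Its weight lies between $3\delta r$ and $4r$. The sites of one subcurve have total weight at most
\[
\varepsilon s+3\delta r\varepsilon^{-a_d}=4\varepsilon s.
\]
This gives at most $8\varepsilon L$ for each $i$, and at most $8L$ in total.

To see that such a ball $B$ is served, let $c$ be its center and $y$ a point of $\Gamma$ nearest to $c$. Let $R=|c-y|\ge r$ and $u=(c-y)/R$. The subcurve containing $y$ has a pair $(x,h)$ with $\langle y-x,u\rangle\le h$. Then
\[
|x-c|^2=R^2+2R\langle y-x,u\rangle+|x-y|^2\le\Bigl(R+h+\frac{s^2}{2R}\Bigr)^2.
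\]
Consequently $\dist(x,B)\le\dist(y,B)+h+\delta r/2\le h+3\delta r$.

Finally, replace each site $(x,h)$ by $(x',h')$, where $h'$ is the power of two with $2h\le h'<4h$ and $x'$ is a point of $\frac{h'}d\mathbb{Z}^d$ nearest to $x$. Since $|x-x'|\le h'/2$, this is a dyadic site. It serves every ball $B$ that was served by $(x,h)$ and has $h\le15\rad(B)$.
\end{proof}

The lower bound $h\ge\delta\rad(B)$ makes the resulting set cover problem local, and this is all that the greedy algorithm needs.

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
For $B\in\CC$, let $S(B)$ be the set of dyadic sites that serve $B$. It has $\delta^{-O(1)}$ elements and can be listed in polynomial time. Among the balls with the same set $S(B)$, keep only one.

We claim that a dyadic site $(x,h)$ serves only $\delta^{-O(1)}$ of the kept balls. A ball $B$ served by $(x,h)$ has radius between $h/64$ and $h/\delta$. Therefore every $(x',h')\in S(B)$ satisfies
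\[
\delta h/64\le h'\le64h/\delta\qquad\text{and}\qquad|x-x'|\le67h/\delta.
\]
The number $K$ of such dyadic sites is $\delta^{-O(1)}$. Whether $(x',h')$ serves the ball with center $c$ and radius $r$ is determined by the signs of
\[
|x'-c|^2-(r+h')^2,\qquad h'-\delta r,\qquad\text{and}\qquad64r-h'.
\]
These are affine functions of the point $(c,r,|c|^2-r^2)\in\RR^{d+2}$. As $3K$ affine functions on $\RR^{d+2}$ have $O(K^{d+2})$ sign patterns, the claim follows.

Chv\'atal~\cite{chvatal} proved that the greedy algorithm for weighted set cover has ratio at most $1+\ln k$ when all sets have size at most $k$. Here this ratio is $O(\log(1/\delta))=O(\log\log n)$. By Lemma~\ref{lem-sites}, we thus find sites of total weight $O(\log\log n)\cdot\opt$ that serve all the kept balls, and hence all of $\CC$.

For each chosen site $(x,h)$, add to $\Gamma$ a detour of length $O(h)$ through $\Pi(x,h)$. By Observation~\ref{obs-grid}, these detours visit all balls of $\CC$. The detour through $\Pi(o,1)$ and the detours to the balls of radius less than $1/n$ complete the tour, at an additional cost of $O(1)=O(\opt)$.
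\end{proof}

\section{Lower bounds}

We reduce from the hitting set problem, representing vertices by short detours from a curve that the tour has to follow. One copy of an instance is not enough, because the curve is much longer than all the detours together. However, a copy can be drawn on an almost straight curve, and then each segment of this curve can be replaced by a smaller copy. The detours add up over the scales, while the length of the curve grows only by the square of its slope at each scale. This behavior of flat snowflake curves is familiar from the work of Jones~\cite{jones}.

Let $\HH$ be a hypergraph with $m$ vertices and at least one edge. Its edges are nonempty and may be repeated. Let $\tau(\HH)$ be the minimum size of a set of vertices meeting all edges. A \emph{$P$-model} of $\HH$ in $\RR^D$ consists of a point $\varphi(v)\in\RR^D$ for each vertex $v$ and an affine function $F_E\colon\RR^D\to\RR$ with $|\nabla F_E|\le1$ for each edge $E$, such that
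\begin{itemize}
\item[(i)] $F_E(\varphi(v))\ge0$ for all $v$ and $E$, and $F_E(\varphi(v))\le1$ if $v\in E$;
\item[(ii)] for every vertex $v$ and every $h\ge1$, some set of at most $32h$ vertices meets all edges $E$ with $F_E(\varphi(v))\le h$; and
\item[(iii)] in some cyclic order, the points $\varphi(v)$ form a closed polygon of length at most $Pm$.
\end{itemize}
Condition (ii) ensures that a long detour is no more useful than the corresponding number of short ones. Condition (iii) bounds the number of scales in terms of $P$ alone.

\begin{lemma}\label{lem-snow}
Fix $D$, and let $P\ge100$ be an integer. Given a hypergraph $\HH$ with $m$ vertices and a rational $P$-model of $\HH$ in $\RR^D$, one can construct a family $\BB$ of $n$ balls in $\RR^{D+2}$ such that $2^{P^6}\le n\le|E(\HH)|\cdot(Pm)^{O(P^6)}$ and
\[
\Omega\bigl(P^6\tau(\HH)\bigr)\le\opt(\BB)\le O\bigl(P^6(\tau(\HH)+m/P)\bigr).
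\]
The construction takes time polynomial in $n$ and the size of the model.
\end{lemma}
\begin{proof}
\emph{One copy.} Let $\ell=P^3m$ and $R=P^5m$. Translate the model so that one of the points $\varphi(v)$ is $0$. Let $\psi\colon[-\ell,\ell]\to\RR^D$ traverse the polygon from (iii) at constant speed, starting and ending at $0$. Then $|\psi|\le Pm$ and $|\psi'|\le P^{-2}$. For $|x|\le\ell$, let
\[
w(x)=\sqrt{R^2-\ell^2}-\sqrt{R^2-x^2-|\psi(x)|^2}.
\]
For $|x|>\ell$, let $\psi(x)=0$ and $w(x)=0$. Define a curve in $\RR\times\RR^D\times\RR$ by
\[
\Gamma(x)=(x,\psi(x),w(x))\qquad\text{for }|x|\le100R.
\]
With $o=(0,0,\sqrt{R^2-\ell^2})$, we have $|\Gamma(x)-o|\ge R$, and equality holds for $|x|\le\ell$. Moreover, $|w'|\le2\ell/(R/2)=4P^{-2}$. Hence $\Gamma$ has slope at most $5P^{-2}$ with respect to the first axis, and
\begin{equation}\label{eq-length}
\len(\Gamma)\le200R+2\ell\cdot\tfrac{25}2P^{-4}\le200R\,(1+P^{-6}).
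\end{equation}

For an edge $E$ and a point $z=(x,y,w)$, let
\[
\pi_E(z)=|z-o|^2-R^2+R\bigl(F_E(y)+1\bigr).
\]
Completing the square gives $\pi_E(z)=|z-c_E|^2-R_E^2$, where
\[
c_E=o-\tfrac R2(0,\nabla F_E,0),\qquad R_E^2=R^2+\tfrac14R^2|\nabla F_E|^2-R\bigl(F_E(0)+1\bigr).
\]
By (i) and (iii), $0\le F_E(0)\le1+Pm$, and so $R/2\le R_E\le2R$. Let $B_E$ be the ball with center $c_E$ and radius $R_E$. It lies within distance $7R/2$ of the origin.

As $F_E$ is affine, (i) implies $F_E(\psi(x))\ge0$. Thus $\pi_E$ is positive on $\Gamma$, and $B_E$ is disjoint from $\Gamma$. Writing $\mu=\dist(\Gamma(x),B_E)$, we have
\begin{equation}\label{eq-power}
R\bigl(F_E(\psi(x))+1\bigr)\le\pi_E(\Gamma(x))=\mu(\mu+2R_E),
\end{equation}
with equality for $|x|\le\ell$. It follows that $\dist(\Gamma,B_E)\ge1/5$. For each vertex $v$, fix $x_v\in[-\ell,\ell]$ with $\psi(x_v)=\varphi(v)$. If $v\in E$, then the equality in \eqref{eq-power} gives $\dist(\Gamma(x_v),B_E)\le2$.

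\smallskip
\emph{The iteration.} Let $G$ be the polygonal path through the points $\Gamma(x)$ with $x\in\frac1{50}\mathbb{Z}$. It has $10^4R$ edges, each of length at most $1/25$. Let $I_0$ be the segment joining the ends of $\Gamma$; this is the only segment of level $0$. For each segment $I$ of level $j<P^6$, fix a similarity $S_I$ that maps $I_0$ onto $I$, and let $\lambda_I$ be its ratio. The edges of $S_I(G)$ are the \emph{children} of $I$, and they have level $j+1$. The segments of level $P^6$ form a path $G^*$, whose vertices include the ends of the segments of all levels.

Let $\BB$ consist of the balls $S_I(B_E)$ for all edges $E$ and all segments $I$ of level less than $P^6$, together with the vertices of $G^*$ as balls of radius zero. The number of balls is as claimed. The ratios $\lambda_I$ at level $j$ sum to $(\len(G)/200R)^j$. Hence \eqref{eq-length} implies
\begin{equation}\label{eq-sum}
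\len(G^*)\le600R\qquad\text{and}\qquad P^6\le\sum_I\lambda_I\le3P^6.
\end{equation}

\smallskip
\emph{From a hitting set to a tour.} Traverse $G^*$ in both directions. For each $I$ and each vertex $v$ of a minimum hitting set of $\HH$, add a detour through $S_I(\Pi(\Gamma(x_v),2))$. The point $\Gamma(x_v)$ is within distance $1/25$ of a vertex of $G$, so this detour has length $O(\lambda_I)$. By Observation~\ref{obs-grid}, we obtain a tour of $\BB$. By \eqref{eq-sum}, its length is $O(R+P^6\tau(\HH))$, as required.

\smallskip
\emph{From a tour to a hitting set.} For a segment $I$ with ends $a$ and $b$, let $\Diamond(I)$ be the intersection of the two closed cones of half-angle $30^\circ$ with apexes $a$ and $b$ and axes pointing along $I$. It has diameter $\len(I)$, and $\Diamond(I_0)$ contains the ball of radius $50R$ around the origin.

Each edge $J$ of $G$ makes an angle less than $1^\circ$ with the first axis. So the interior of $\Diamond(J)$ projects into the open interval between the first coordinates of the ends of $J$, and these interiors are pairwise disjoint. We also have $\Diamond(J)\subseteq\Diamond(I_0)$, because $J$ either lies on $I_0$ or lies within distance $2\ell$ of the origin. Consequently, the sets $\Diamond(I)$ are nested along descendants, and they have disjoint interiors for any two segments neither of which descends from the other.

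Let $T$ be a tour of $\BB$, and fix $I$. The curve $S_I^{-1}(T)$ meets all the balls $B_E$ and contains the ends of $\Gamma$. Let $Z$ be the set given for it by Lemma~\ref{lem-vitali}. Each $z\in Z$ lies in a ball $B_E$, so $|z|\le7R/2$ and $1/5\le\rho(z)\le4R$. Therefore $U_z$ lies in the interior of $\Diamond(I_0)$. It is at distance at least $1/10$ from $\Gamma$, and thus it is disjoint from $\Diamond(J)$ for every edge $J$ of $G$. It follows that the balls $S_I(U_z)$, taken over all $I$ and the corresponding sets $Z$, are pairwise disjoint.

For $z\in Z$, let $\Gamma(x_z)$ be a point of $\Gamma$ nearest to $z$. The point $\psi(x_z)$ lies on a side of the polygon from (iii); let $\varphi(v_z)$ be the nearer end of this side. Each function $F_E$ is nonnegative at the other end, so $F_E(\varphi(v_z))\le2F_E(\psi(x_z))$. By Lemma~\ref{lem-vitali}(b), for each edge $E$ there is $z\in Z$ with $\dist(\Gamma(x_z),B_E)\le2\rho(z)\le8R$. For this $z$, inequality \eqref{eq-power} gives $F_E(\psi(x_z))\le24\rho(z)$, and hence $F_E(\varphi(v_z))\le48\rho(z)$. Applying (ii) to each $v_z$ with $h=48\rho(z)\ge1$, we conclude that
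\[
\tau(\HH)\le32\cdot48\sum_{z\in Z}\rho(z).
\]
By Lemma~\ref{lem-vitali}(a), the part of $T$ in the balls $S_I(U_z)$ for $z\in Z$ has length at least $\lambda_I\tau(\HH)/3072$. Summing over $I$ and using \eqref{eq-sum}, we get $\len(T)\ge P^6\tau(\HH)/3072$.

\smallskip
Finally, we can take each $S_I$ to be a composition of similarities that map $I_0$ onto edges of $G$, and compute all the data to polynomially many bits. We replace each ball by a rational ball that contains it and lies in its $(1/n)$-neighborhood. This decreases the optimum by at most $2$, which does not affect the bounds.
\end{proof}

We now need hard hypergraphs that have $P$-models with $P$ an arbitrarily small power of $m$. Their building block is a set system on the edges of a hypercube. It is a variant of the system of rectangles used by Pach and Tardos~\cite{pt} to bound the size of $\varepsilon$-nets from below.

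Let $t\ge4$ be an integer. A \emph{route} is a pair $Q=(x,y)$ of vertices of $\{0,1\}^t$ such that the set $K(Q)=\{k\colon x_k\ne y_k\}$ has at least $t/2$ elements. We view it as the path from $y$ to $x$ that corrects the coordinates in increasing order, so that after step $k$ it is at $(x_1,\ldots,x_k,y_{k+1},\ldots,y_t)$. An \emph{arc} is a directed edge of the hypercube, and $g=t2^t$ denotes the number of arcs. We encode an arc in direction $k$ by two binary strings $(a_1,\ldots,a_k)$ and $(a'_k,\ldots,a'_t)$ with $a_k\ne a'_k$. The route $(x,y)$ uses this arc exactly when $x$ begins with $a$ and $y$ ends with $a'$.

The next lemma is a case of a theorem of Leader and Long~\cite{ll}. We include the well-known token argument for increasing trails in edge-ordered graphs (cf.~\cite{gk}), which proves it in a few lines.

\begin{lemma}\label{lem-token}
Every set of at most $g/4$ arcs is avoided by some route.
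\end{lemma}
\begin{proof}
Delete the edges underlying these arcs. At least $g/4$ of the $g/2$ edges remain. Put a token on each vertex, and for $k=1,\ldots,t$, swap the tokens at the ends of each remaining edge in direction $k$. The $2^t$ tokens make at least $g/2$ moves in total, so one of them moves at least $t/2$ times. Its path is the required route.
\end{proof}

On the other hand, a few directions suffice to hit most routes, and we can choose them in many ways that rarely fail together.

\begin{lemma}\label{lem-labels}
For every $q\ge2$, there are nonempty sets $A_1,\ldots,A_q\subseteq\{1,\ldots,t\}$ of size at most $\lceil\log q\rceil$ such that for every route $Q$, fewer than $t$ indices $\alpha$ satisfy $A_\alpha\cap K(Q)=\emptyset$.
\end{lemma}
\begin{proof}
Form each set from $\lceil\log q\rceil$ independent uniform samples. A fixed set of at least $t/2$ directions is disjoint from $A_\alpha$ with probability at most $1/q$. This happens for at least $t$ indices with probability at most $\binom qtq^{-t}\le1/t!$. Since $2^t<t!$, the union bound finishes the proof.
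\end{proof}

We combine these objects with a constraint satisfaction problem, following the general pattern of the set cover reduction of Lund and Yannakakis~\cite{ly}. In a related recent work, Elbassioni, Gajjala and Ray~\cite{egr} derive hardness of hitting halfspaces in $\RR^6$ from an integrality gap for rectangles.

An \emph{$r$-CSP} $\Phi$ with alphabet $\{1,\ldots,q\}$ is a list of constraints, each specifying an ordered $r$-tuple of distinct variables and a set of accepted $r$-tuples of values. The \emph{value} of $\Phi$ is the largest fraction of the constraints satisfied by one assignment.

Suppose that $\Phi$ has $M\le b^s$ constraints, where $b\ge2$ and $s\ge1$ are integers. The elements $p=(p(1),\ldots,p(s))$ of $\{0,\ldots,b-1\}^s$ are called \emph{positions}. Assign a constraint $C_p$ to each position so that every constraint is used $\lfloor b^s/M\rfloor$ or $\lceil b^s/M\rceil$ times. A \emph{slot} is a pair $(i,p)$ with $1\le i\le r$, and $\var(i,p)$ is the $i$-th variable of $C_p$.

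The hypergraph $\HH_\Phi$ has a vertex $(i,p,e)$ for every slot $(i,p)$ and every arc $e$, so it has $m=rb^sg$ vertices. To form an edge, choose a constraint $C$ with variables $u_1,\ldots,u_r$, positions $p_1,\ldots,p_r$ with $\var(i,p_i)=u_i$, and routes $Q_1,\ldots,Q_r$ such that
\begin{equation}\label{eq-edge}
\begin{gathered}
\text{for every tuple $(\alpha_1,\ldots,\alpha_r)$ accepted by $C$,}\\
\text{there is $i$ with }A_{\alpha_i}\cap K(Q_i)\ne\emptyset.
\end{gathered}
\end{equation}
Each such choice gives the edge $\{(i,p_i,e)\colon 1\le i\le r\text{ and $Q_i$ uses $e$}\}$. Edges exist, since routes that use all $t$ directions satisfy \eqref{eq-edge}.

\begin{lemma}\label{lem-gap}
If $\Phi$ has value $1$, then $\tau(\HH_\Phi)\le\lceil\log q\rceil m/t$. If $\Phi$ has value less than $\frac14(rt)^{-r}$, then $\tau(\HH_\Phi)\ge m/(8r)$.
\end{lemma}
\begin{proof}
Given a satisfying assignment, take in each slot all arcs with directions in $A_\alpha$, where $\alpha$ is the value of the variable of the slot. These are at most $\lceil\log q\rceil m/t$ vertices, and they meet every edge by \eqref{eq-edge}.

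Conversely, let $W$ be a hitting set with $|W|<m/(8r)=b^sg/8$. Call a slot \emph{light} if at most $g/4$ of its vertices belong to $W$, and call a position $p$ \emph{good} if all the slots $(i,p)$ are light. Fewer than $b^s/2$ slots are not light, so more than half of the positions are good.

For each variable $u$ and index $i$ such that some light slot $(i,p)$ has $\var(i,p)=u$, fix one such slot. By Lemma~\ref{lem-token}, some route $Q_{u,i}$ avoids the arcs of $W$ in this slot. Let $\Lambda_u$ be the set of values $\alpha$ such that $A_\alpha\cap K(Q_{u,i})=\emptyset$ for one of these routes. By Lemma~\ref{lem-labels}, $|\Lambda_u|\le rt$.

Let $p$ be good and let $u_1,\ldots,u_r$ be the variables of $C_p$. All the routes $Q_{u_i,i}$ are defined. They cannot satisfy \eqref{eq-edge} for $C_p$, since together with the fixed slots they would give an edge disjoint from $W$. Hence $C_p$ accepts a tuple from $\Lambda_{u_1}\times\cdots\times\Lambda_{u_r}$.

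Give each variable $u$ an independent uniform value from $\Lambda_u$, or any value if $\Lambda_u$ is empty. For each good $p$, this satisfies $C_p$ with probability at least $(rt)^{-r}$. Each constraint occupies at most $2b^s/M$ positions, so the value of $\Phi$ is at least $\frac14(rt)^{-r}$.
\end{proof}

In the following model, the number $s$ of digits affects the dimension but not the exponent in $P$. This is how we gain from a large dimension.

\begin{lemma}\label{lem-model}
Fix $r$ and $s$, and let $D=r(2s+7)$. If $b$ is sufficiently large and $t^t\le b$, then $\HH_\Phi$ has an explicit rational $b^6$-model in $\RR^D$.
\end{lemma}
\begin{proof}
For a binary string $a$ indexed by an interval in $\{1,\ldots,t\}$, let
\[
X(a)=\sum_ja_jt^{-j}\qquad\text{and}\qquad Y(a)=\sum_ja_jt^{j-t-1}.
\]
Consider a vertex $v=(i,p,e)$, where the arc $e$ has direction $k$ and is encoded by $a$ and $a'$. Consider also an edge $E$ whose $i$-th position is $p_i$ and whose $i$-th route is $(x,y)$. We define
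\begin{align*}
f_E(v)={}&g\sum_{j=1}^sb^j\bigl(p(j)-p_i(j)\bigr)^2\\
&+t^{2(k+1)}\bigl(X(x)-X(a)\bigr)^2+t^{2(t-k+2)}\bigl(Y(y)-Y(a')\bigr)^2.
\end{align*}
If $x$ begins with $a$, then $|X(x)-X(a)|\le2t^{-k-1}$, and the second term is at most $4$. If $x$ and $a$ first differ at an index $j\le k$, then $|X(x)-X(a)|\ge t^{-j}/2$, and the second term is at least $t^{2(k-j+1)}/4$. Symmetrically, the third term is at most $4$ if $y$ ends with $a'$, and it is at least $t^{2(j-k+1)}/4$ if $y$ and $a'$ last differ at an index $j\ge k$. In particular, $f_E\ge0$ everywhere and $f_E\le8$ on $E$.

We claim that for every $v$ and $h\ge1$, the edges $E$ with $f_E(v)\le h$ can be hit by at most $4h$ vertices. Suppose first that $h\ge g$, and let $J\ge0$ be the largest integer with $gb^J\le h$. These edges have $p_i(j)=p(j)$ for all $j>J$. There are thus at most $b^J$ possibilities for the slot $(i,p_i)$, and we take all vertices of these slots. Their number is at most $gb^J\le h$.

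Suppose now that $h<g$, so that $p_i=p$. Let $\nu\ge0$ be the largest integer with $t^{2\nu}\le4h$. By the estimates above, $x_j=a_j$ for $j\le k-\nu$ and $y_j=a'_j$ for $j\ge k+\nu$. If $\nu=0$, then $v\in E$ and one vertex suffices. Otherwise, there are at most $2^{2\nu-1}$ possibilities for the vertex of the hypercube at which the route is after step $k$. The route uses one of the $2t$ arcs incident with this vertex. Taking all these arcs in the slot $(i,p)$ requires at most $t4^\nu\le t^{2\nu}\le4h$ vertices. This proves the claim.

Split the coordinates of $\RR^D$ into $r$ groups of size $2s+7$. Let $\varphi_0(v)$ be zero outside the $i$-th group, and let its $i$-th group consist of the numbers
\begin{gather*}
gb^s,\qquad gb^jp(j)\ \text{ and }\ gb^jp(j)^2\quad\text{for }1\le j\le s,\\
t^{2(k+1)}X(a)^l\ \text{ and }\ t^{2(t-k+2)}Y(a')^l\quad\text{for }l\in\{0,1,2\}.
\end{gather*}
Expanding the squares gives $f_E(v)=\langle\theta_E,\varphi_0(v)\rangle$, where the vector $\theta_E$ depends only on $E$ and has entries of absolute value at most $2b^2$. Let
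\[
\varphi=b^2D\varphi_0\qquad\text{and}\qquad F_E(z)=\frac{\langle\theta_E,z\rangle}{8b^2D}.
\]
Then $|\nabla F_E|\le1$ and $F_E(\varphi(v))=f_E(v)/8$. Hence (i) holds, and (ii) follows from the claim.

For (iii), order the vertices first by $i$, then lexicographically by $p$ with $p(s)$ as the most significant digit, and then arbitrarily. Along this cyclic order, each coordinate of $\varphi_0$ that involves $p(j)$ changes $O(b^{s-j+1})$ times, each time by at most $gb^{j+2}$. The coordinate $gb^s$ of each group changes at most twice. Each remaining coordinate changes by at most $t^{2t+2}\le b^3$ in each of the $m$ steps. Thus the polygon of $\varphi_0$ has length $O(b^3m)$. The polygon of $\varphi$ has length $O(b^5m)$, which is at most $b^6m$ for large $b$.
\end{proof}

The last ingredient is the low-error PCP theorem of Raz and Safra~\cite{rs} and Arora and Sudan~\cite{as}. It gives a constant number of queries and an alphabet of size polynomial in the inverse of the error, for every error down to $2^{-(\log N)^\beta}$ with some $\beta>0$; see the introduction of~\cite{dhk} for this formulation. We need only the following case, in which dummy variables are used to make the variables of each constraint distinct.

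\begin{theorem}[\cite{rs,as}]\label{thm-pcp}
There is an integer $r$ such that the following holds for every constant $C>0$. A 3CNF formula of length $N$ can be transformed in polynomial time into an $r$-CSP with alphabet size $(\log N)^{O(1)}$, whose value is $1$ if the formula is satisfiable and at most $(\log N)^{-C}$ otherwise.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
We may assume that $\gamma<1$ and that $N$ is large. Apply Theorem~\ref{thm-pcp} with $C=r+1$. The resulting CSP $\Phi$ has alphabet size $q=(\log N)^{O(1)}$ and at most $N^A$ constraints, for an absolute constant $A$. Let
\[
s=\lceil100A/\gamma\rceil,\qquad d_0=r(2s+7)+2,\qquad b=\lceil N^{\gamma/100}\rceil,\qquad P=b^6,
\]
and let $t$ be the largest integer with $t^t\le b$. Then $b^s\ge N^A$ and $t=\Theta(\log N/\log\log N)$. In particular, $(\log N)^{-r-1}<\frac14(rt)^{-r}$.

Find the sets from Lemma~\ref{lem-labels} by exhaustive search, in time $2^{(\log N)^{O(1)}}$. Construct the hypergraph $\HH_\Phi$, which has $N^{O(1)}$ vertices and edges, and its $P$-model from Lemma~\ref{lem-model}. Lemma~\ref{lem-snow} then gives a family $\BB$ of $n$ balls in $\RR^{d_0}$ with
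\[
b^{36}\le\log n\le O(b^{36}\log N)\le N^{\gamma/2}.
\]
Thus $\log\log n=\Theta(\log N)$.

By Lemmas~\ref{lem-snow} and~\ref{lem-gap}, we have $\opt(\BB)=O(P^6m\lceil\log q\rceil/t)$ if the formula is satisfiable, and $\opt(\BB)=\Omega(P^6m)$ otherwise. The ratio between these bounds is
\[
\Omega\Bigl(\frac t{\lceil\log q\rceil}\Bigr)=\Omega\Bigl(\frac{\log N}{(\log\log N)^2}\Bigr)=\Omega\Bigl(\frac{\log\log n}{(\log\log\log n)^2}\Bigr).
\]
For $d>d_0$, we use the balls in $\RR^d$ with the same centers and radii. This does not change the optimum, since any tour can be projected orthogonally to $\RR^{d_0}$. If $c$ is small enough, the assumed algorithm therefore distinguishes the two cases. The total running time is $n^{O(1)}+2^{(\log N)^{O(1)}}=2^{O(N^\gamma)}$.
\end{proof}

\section{Conclusions}

We have shown that shortest tours of balls can be approximated within $O(\log\log n)$ in every fixed dimension. In large dimensions, this is optimal up to a factor $(\log\log\log n)^2$, unless 3SAT can be solved in time $2^{O(N^\gamma)}$ for every $\gamma>0$. Two questions remain.
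\begin{itemize}
\item Is there a constant-factor approximation for balls in $\RR^3$? The dimension in our reduction is spent on the digits of the positions and on the arity of the constraints, so small dimensions seem to need a different construction.
\item Can the factor $(\log\log\log n)^2$ be removed from Theorem~\ref{thm-lower}? One of its two factors comes from the size of the sets in Lemma~\ref{lem-labels}, and the other from the encoding in base $t$ in Lemma~\ref{lem-model}.
\end{itemize}

\end{document}
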